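\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\title[Dual complex of separably rationally connected degenerations]
{Dual complex of separably rationally connected degenerations in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\RHom}{RHom}

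\begin{document}
\begin{abstract}
We prove that the Berkovich space of a smooth projective separably rationally connected variety
in characteristic $p>0$ is contractible after inverting $p$.
As an application, we obtain the same statement for dual complexes of degenerations in every dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The dual complex of a simple normal crossing divisor records which of its components meet.
For the special fiber of a degeneration, it has the homotopy type of the Berkovich space $X^{\an}$
of the generic fiber $X$ \cite{Thu07}.
In \cite[Theorem 4]{dFKX17}, de Fernex, Koll\'ar and Xu prove that this complex is contractible for
a degeneration of rationally connected varieties in characteristic zero.
Extensions to Berkovich spaces over $\mathbb{C}((t))$ and to rationally connected fibrations are given in \cite{BF19} and \cite{Bur26}.

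These proofs run a minimal model program, which is not available in positive characteristic and high dimension.
The decomposition of the diagonal \cite{BS83} shows in any characteristic that the reduced rational homology vanishes,
but it cannot exclude torsion.
Indeed, it applies equally to Enriques surfaces, which have degenerations with dual complex $\mathbb{RP}^2$.

Our main theorem extends the contractibility to characteristic $p$, in all dimensions and at all primes different from $p$.

\begin{thm}[{$=$ Theorem \ref{thm:berk}}]\label{thm:main1}
Let $K$ be a complete non-archimedean field of characteristic $p>0$,
and let $X$ be a smooth projective separably rationally connected variety over $K$.
Then $X^{\an}$ is simply connected, and $H_i(X^{\an},\ZZ[1/p])=0$ for all $i>0$.
If the torsion order of $X$ is prime to $p$, then $X^{\an}$ is contractible.
\end{thm}

\noindent
No model of $X$ and no resolution of singularities is assumed.
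The theorem implies that all homotopy groups of $X^{\an}$ are finite $p$-groups.
We do not prove that these $p$-groups vanish when $p$ divides the torsion order (see Remark \ref{rmk:p}).
For degenerations we obtain the following statement.

\begin{thm}[{$=$ Theorem \ref{thm:dual}}]\label{thm:main2}
Let $\mathcal{X}\to B$ be a projective morphism from a smooth variety onto a smooth curve
over an algebraically closed field of characteristic $p>0$.
Assume that the generic fiber is smooth and separably rationally connected,
and that the support $E$ of a closed fiber has simple normal crossings.
Then the dual complex $\mathcal{D}(E)$ is simply connected and $\ZZ[1/p]$-acyclic.
\end{thm}

The proof has two parts. The first part (Section \ref{section:maps}) is algebraic and does not involve the valuation of $K$.
We show that the space of rational maps from a curve to $X$ has trivial \'etale homology with $\mathbb{F}_{\ell}$-coefficients for $\ell\neq p$
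(Theorem \ref{thm:acyclic}), and we deduce a vanishing theorem for zero-cycles over function fields of curves (Proposition \ref{prop:suslin}).
Such spaces of rational maps were studied by Gaitsgory \cite{Gai13} and Barlev \cite{Bar14},
and \cite{Gai13} proves their contractibility for targets covered by open subsets of affine space.
We use the smoothing of combs \cite{Kol96, GHS03}.
For recent applications of this kind of flexibility to one-cycles, see \cite{HW26} over $\mathbb{C}$ and \cite{TX26}.
The decisive step is to examine the generic $\ell$-isogeny of elliptic curves at the two cusps of $X_0(\ell)$.
At one cusp it induces an injection on the homology of the space of maps, and at the other it acts as multiplication by $\ell$
on the lowest homology of a space of loops.

The second part (Section \ref{section:berk}) passes from curves to Berkovich spaces.
Restricting to a generic curve so as to preserve Galois groups is an idea from \cite{GHMS05} and \cite{Sta13}.
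We prove a version for valued fields (Lemma \ref{lem:bertini}), which allows the resulting local null-homotopies to be glued along a skeleton.

\section{Preliminaries}

\subsection{Notation}\label{subsection:notation}

\begin{itemize}
\item All fields have characteristic $p>0$. We fix a prime $\ell\neq p$ and set $\Lambda=\mathbb{F}_{\ell}$.
The letter $k$ denotes an algebraically closed field. Non-archimedean fields are non-trivially valued.

\item A variety is \textit{separably rationally connected} if it is so over an algebraic closure.
A smooth projective separably rationally connected variety $X$ over $k$ has the following properties
(\cite[Theorem IV.3.9, Section II.3]{Kol96} and \cite[Corollaire 3.6]{Deb03}).
\begin{itemize}
\item[(R1)] For $x,y\in X(k)$ there is a very free curve $g:\PP^1\to X$ with $g(\infty)=x$ and $g(0)=y$.
Evaluation at $(0,\infty)$ is smooth at $g$, and the tangent vectors of very free curves through $x$ span $T_xX$.
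\item[(R2)] The \'etale fundamental group of $X$ is trivial.
\end{itemize}
We always assume $\dim X>0$.

\item The \textit{torsion order} of such an $X$ is the least $N>0$ with $N([\eta]-[x_0])=0$ in $\mathrm{CH}_0(X_{k(X)})$,
where $\eta$ is the generic point and $x_0\in X(k)$.
Over a non-archimedean field, it is computed over the completed algebraic closure.

\item A valuation ring is \textit{aic} if its fraction field is algebraically closed.

\item A \textit{prestable curve} is a flat projective family of connected nodal curves, possibly with markings.
A \textit{contraction} is a morphism of prestable curves which only contracts trees of rational curves in the fibers.
\end{itemize}

\subsection{Homology of presheaves}

Let $\Omega$ be the completed algebraic closure of $k((\pi))$, and let $(V,\fm)$ be its valuation ring.
For a $V$-scheme or $V$-algebra $T$, we set $\overline{T}=T\otimes_V k$.

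We work over $S=\Spec k$ or $S=\Spec V$.
A \textit{presheaf} is a presheaf of spaces on affine $S$-schemes of finite presentation.
It is evaluated on arbitrary algebras by filtered colimits.
For $T$ of finite presentation over $S$, we set
\[
R\Gamma(T)=R\Gamma_{\text{\'et}}(T,\Lambda)\quad (S=\Spec k),\qquad
R\Gamma(T)=R\Gamma(\overline{T},R\Psi\Lambda)\quad (S=\Spec V).
\]
The second complex is the \'etale cohomology of the rigid generic fiber of $T$ \cite[Theorem 3.5.13]{Hub96}.
Both complexes have finite cohomology and satisfy the K\"unneth formula (for nearby cycles, see \cite[Section 4]{HS23}).

For a presheaf $E$, we define $R\Gamma(E)$ as the homotopy limit of $R\Gamma(T)$ over all $T\to E$.
We define $H_*(E)$ as the homology of the homotopy colimit of the dual complexes.
A morphism is an \textit{equivalence} if it is bijective on $H_*$, and a \textit{universal equivalence} if all its base changes are equivalences.
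It is enough to check the base changes to affine schemes.
We call $E$ \textit{acyclic} if $E\to S$ is an equivalence, and \textit{connected} if $H_0(E)=\Lambda$.

Homology commutes with homotopy colimits and satisfies the K\"unneth formula.
In particular, if $B$ is connected, then the restrictions of a morphism $E\times B\to E'$ to two sections of $B$ agree on homology.
We call such restrictions \textit{homotopic}.
For $S=\Spec k$, homology is unchanged by extension of the algebraically closed base field.

A \textit{test ring} is an aic valuation ring which is faithfully flat over $S$.
If $W$ is a test ring over $V$, then $\overline{W}=W/\fm W$ is a test ring over $k$.

\begin{lem}\label{lem:points}
If $E(W)\to E'(W)$ is a weak homotopy equivalence for every test ring $W$, then $E\to E'$ is an equivalence.
\end{lem}
\begin{proof}
The functor $R\Gamma$ is bounded below, and it satisfies h-descent by proper base change.
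The aic valuation rings form a conservative family of points for the h-topology (\cite{GK15}, see also \cite{BM21}).
This proves the lemma for $S=\Spec k$.

For $S=\Spec V$, set $D=\Spec V/\pi\sqcup\Spec V[1/\pi]$. Then $R\Gamma(E\times D)=0$ for every $E$.
An aic valuation ring over $V$ is a test ring exactly when it does not factor through $D$.
Hence the same argument applies to the cone of $\Lambda[E\times D]\to\Lambda[E]$.
\end{proof}

By this lemma, we may replace presheaves by their sheafifications for the topology whose covers are
the finite families which are surjective on test rings. We do so without comment.

For a presheaf $E$ over $\Omega$, we define a presheaf over $V$ by $E^{\an}(T)=E(T_{\Omega})$.
For a presheaf $E$ over $k$, we set $\overline{E}(T)=E(\overline{T})$.
The same formula defines $\overline{E}$, as a presheaf over $B$, when $E$ is a presheaf over a $V$-scheme $B$.

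\begin{lem}\label{lem:nearby}
The following hold.
\begin{enumerate}
\item $H_*(E^{\an})\cong H_*(E)$, naturally in the presheaf $E$ over $\Omega$.
\item Let $T$ be of finite presentation over $V$, and let $D\subset\overline{T}$ be closed.
Let $]D[\,\subset T$ be the presheaf of maps $T'\to T$ which send $\overline{T'}$ into $D$.
Then $R\Gamma(]D[)=R\Gamma(D,R\Psi\Lambda)$.
\item Let $B$ be of finite presentation over $V$, and let $Y$ be an algebraic stack smooth over $B$.
Then $Y\to\overline{Y}$ is a universal equivalence, and it is surjective on test rings.
\item $H_*(\overline{E})\cong H_*(E)$, naturally in the presheaf $E$ over $k$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), we may assume that $E$ is an affine scheme.
Then $E^{\an}$ is the union of models of an exhausting sequence of affinoids,
and (1) is the comparison of algebraic and analytic \'etale cohomology \cite[Section 3.8]{Hub96}.
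Assertion (2) is the comparison theorem for tubes (\cite[Section 3]{Ber96}, \cite[Section 3]{Hub98}).

We prove (3). Surjectivity follows from Hensel's lemma.
Test rings and their reductions are strictly henselian, so a smooth hypercover reduces us to the case where $Y$ is affine.
A map $T\to\overline{Y}$ gives a section $D$ of $\overline{T\times_BY}\to\overline{T}$,
and $T\times_{\overline{Y}}Y$ agrees with $]D[$ on test rings.
By (2) and smooth base change, $]D[\,\to T$ is an equivalence.

Both sides of (4) commute with homotopy colimits and satisfy h-descent.
By \cite{dJ96}, we may assume that $E$ is a smooth scheme. Then (4) follows from (3) for $Y=E_V$.
\end{proof}

\subsection{Results on Berkovich spaces}

In this subsection, $K$ is an algebraically closed complete non-archimedean field.
For a field $F\supset K$, let $|F|$ be the space of real absolute values on $F$ extending that of $K$, with the topology of pointwise convergence.
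An absolute value is \textit{monomial} in $x=(x_1,\ldots,x_n)$ if the $x_i$ are algebraically independent and
$|\sum a_{\nu}x^{\nu}|=\max|a_{\nu}||x^{\nu}|$ for all $a_{\nu}\in K$.

\begin{thm}[{\cite[Th\'eor\`eme 5.1]{Duc12}}]\label{thm:ducros}
Let $F/K(x)$ be a finite extension, and let $P\subset|K(x)|$ be a compact set of absolute values monomial in $x$.
Then $P$ has a finite closed cover over whose members $|F|\to|K(x)|$ has continuous sections.
\end{thm}

\begin{thm}[{\cite{BY15}, \cite[Corollaire 3.14]{Poi13}}]\label{thm:tensor}
Let $M_1$ and $M_2$ be valued extensions of an algebraically closed real-valued field $M$.
Then the tensor product norm on $M_1\otimes_MM_2$ is multiplicative.
\end{thm}

Let $X$ be a projective variety of dimension $n$ over $K$.
By \cite[Theorem 11.1.1, Chapter 14]{HL16}, $X^{\an}$ is locally contractible and has a deformation retraction onto a finite polyhedron $\Upsilon$.
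We may require that $\Upsilon$ have pure dimension $n$ and that the retraction preserve all Zariski open subsets.
If $X$ is defined over a complete subfield whose algebraic closure is dense in $K$, then the retraction can be taken Galois equivariant,
and the Galois group acts on $\Upsilon$ through a finite group of piecewise linear maps.

\begin{lem}\label{lem:skeleton}
Assume that $X$ is smooth. Then there is a compact subset $\Sigma\subset|K(X)|\subset X^{\an}$ with the following properties.
\begin{enumerate}
\item The identity of $X^{\an}$ is homotopic to a map into $\Sigma$.
\item $\Sigma$ has a finite closed cover such that, on each member, all absolute values are monomial in one transcendence basis of $K(X)$.
\end{enumerate}
\end{lem}
\begin{proof}
Embed $X$ in a projective space with its standard metric.
By compactness and the implicit function theorem, there is $\epsilon>0$ with the following property.
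For $z\in X^{\an}$ and $0<\rho\le\epsilon$, the ball of radius $\rho$ around the canonical point of $X_{\mathcal{H}(z)}$
is a polydisc of radius $\rho$ in $n$ of the standard affine coordinates.
Let $h(z,\rho)\in X^{\an}$ be the image of its Gauss point.
On the members of a finite closed cover of $X^{\an}$, it is given by $g\mapsto\max_{\nu}|\partial^{[\nu]}g(z)|\rho^{|\nu|}$,
where $\partial^{[\nu]}$ are the Hasse derivatives.
Hence $h$ extends to a homotopy with $h(z,0)=z$, and $h(z,\epsilon)\in|K(X)|$.

Let $\Sigma$ be the image of $h(X^{\an},\epsilon)$ under the retraction onto $\Upsilon$. Then $\Sigma\subset|K(X)|$, and (1) holds.

The polyhedron $\Upsilon$ is embedded by the absolute values of finitely many homogeneous forms \cite[Section 6.2]{HL16}.
On each $n$-dimensional cell, the absolute values of $n$ ratios $x_1,\ldots,x_n$ of these forms are coordinates.
A point of the cell, over an elementary extension, whose coordinates are multiplicatively independent modulo $|K^{\times}|$ is monomial in $x$.
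By definability, the points monomial in $x$ are dense in the cell.
Being monomial in $x$ is a closed condition on $|K(X)|$, and $\Upsilon$ has pure dimension $n$. This proves (2).
\end{proof}

\section{Rational maps from curves}\label{section:maps}

In this section, $X$ is a smooth projective separably rationally connected variety over $k$, and $x_0\in X(k)$ is any point.

\subsection{The space of rational maps}

\begin{defi}
Let $Z\to T$ be a prestable curve or a smooth quasi-projective morphism of relative dimension one.
For $T'\to T$, let $\cR(Z)(T')$ be the set of morphisms $U\to X$, where $U\subset Z_{T'}$ is open and dense in every fiber.
Two morphisms are identified if they agree on a smaller open set of this kind.

If $Z$ is prestable, we define $\cR^{\circ}(Z)$ in the same way, but we require that $U$ contain the nodes and the markings,
and that the markings be sent to $x_0$.
\end{defi}

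\begin{lem}\label{lem:hilb}
Assume that $T$ is noetherian and affine.
Then there are projective $T$-schemes $H_1\subset H_2\subset\cdots$ with compatible maps to $\cR(Z)$ such that the following hold on aic valuation rings.
\begin{enumerate}
\item The maps $H_n\to\cR(Z)$ are jointly surjective.
\item For $T'\to\cR(Z)$ with $T'$ of finite type over $T$, the presheaf $T'\times_{\cR(Z)}H_n$ is a closed subscheme of $T'\times_TH_n$.
\end{enumerate}
\end{lem}
\begin{proof}
We may replace $Z$ by its smooth locus.
For a valuation ring $W$ over $T$, the local rings of $Z_W$ at the generic points of the fibers are valuation rings.
Since $X$ is proper, we have $\cR(Z)(W)=\cR(Z)(\Frac W)$.

Choose a projective compactification $Z'$ of $Z$.
In the Hilbert scheme of $Z'\times X$ over $T$, take the reduced closure of the locus of closures of graphs of rational maps from fibers of $Z$.
Let $H_n$ be the part with the first $n$ Hilbert polynomials, for some enumeration.
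By the first paragraph, every member is a graph near the generic points of the corresponding fiber of $Z$.
By flatness, this defines $H_n\to\cR(Z)$, and (1) follows from properness.
The locus where two rational maps agree on a fiber is constructible and stable under specialization. This proves (2).
\end{proof}

\begin{lem}\label{lem:fiberwise}
The following hold.
\begin{enumerate}
\item Let $T$ be affine of finite type over $k$. If $\cR(Z_t)$ is acyclic for every geometric point $t$ of $T$,
then $\cR(Z)\to T$ is an equivalence.
\item Let $C$ be a prestable curve over $k[[\pi]]$. Assume that the fiber of
\[
\mathrm{sp}:\cR(C_V)\to\overline{\cR(C_k)}
\]
over each element of $\cR(C_k)(k)$ is acyclic, and that this remains true over every algebraically closed extension of $k$.
Then $\mathrm{sp}$ is an equivalence.
\end{enumerate}
\end{lem}
\begin{proof}
Let $H_n^{\bullet}$ be the \v{C}ech nerve of $H_n\to\cR(Z)$.
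By Lemma \ref{lem:hilb}, it is a simplicial projective $T$-scheme, and $\cR(Z)$ is the union of the realizations $|H_n^{\bullet}|$ on test rings.

We prove (1). Let $K_n$ be the derived direct image of $\Lambda$ under $H_n^{\bullet}\to T$, and let $K'_n$ be the cone of $\Lambda\to K_n$.
The sheaves $\mathcal{H}^j(K'_n)$ are constructible.
By proper base change and the assumption, each tower of stalks $(\mathcal{H}^j(K'_n)_t)_n$ has limit zero.
These groups are finite, so the tower is pro-zero.
Fix $j$ and $n$. The supports of the images of $\mathcal{H}^j(K'_m)\to\mathcal{H}^j(K'_n)$ form a decreasing sequence of constructible sets
with empty intersection. Hence they are empty for large $m$.
Thus $(\mathcal{H}^j(K'_n))_n$ is pro-zero, which proves (1).

We prove (2). Take $Z=C$ and let $T'\to\overline{\cR(C_k)}$ be a map from an affine $V$-scheme.
The fiber product of $T'$ and $(H_n^a)_V$ over $\overline{\cR(C_k)}$ is the tube of a closed subset $D_n^a\subset\overline{T'}\times(H_n^a)_k$.
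Pull back the nearby cycles of $H_n^a$ to $D_n^a$, and let $K_n$ be their derived direct image under $D_n^{\bullet}\to\overline{T'}$.
By Lemma \ref{lem:nearby} (2), the K\"unneth formula and the projection formula,
the base change of $|H_n^{\bullet}|$ to $T'$ has cohomology $R\Gamma(\overline{T'},R\Psi\Lambda\otimes K_n)$.
In the same way, the limit of the stalks of $K_n$ at a geometric point is the cohomology of the corresponding fiber of $\mathrm{sp}$.
We conclude as in (1).
\end{proof}

\subsection{A smooth resolution by combs}

\begin{prop}\label{prop:resolution}
Let $C$ be a prestable curve over an affine $k$-scheme $T$.
Then there is a simplicial algebraic stack $Y_{\bullet}$, smooth over $T$ in each degree, with an augmentation to $\cR^{\circ}(C)$,
such that $|Y_{\bullet}(W)|\to\cR^{\circ}(C)(W)$ is a weak homotopy equivalence for every aic valuation ring $W$ over $T$.
\end{prop}

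\begin{proof}
Let $c$ be the divisor of markings.

\vspace{2mm}
\noindent
\textbf{STEP 1.}\ We define $Y_{\bullet}$.

A \textit{comb} is a stable map $\Gamma\to C\times X$ such that $\Gamma\to C$ is a contraction which is an isomorphism near the nodes and the markings,
and such that $f:\Gamma\to X$ sends the markings to $x_0$.
It defines an element of $\cR^{\circ}(C)$.
An \textit{$n$-chain} is a comb $\Gamma_n$ with prestable subcurves $\Gamma_0\subset\cdots\subset\Gamma_n$,
flat over the base and surjecting onto $C$.
Degeneracies repeat a subcurve, and faces omit one.
When $\Gamma_n$ is omitted, we stabilize $\Gamma_{n-1}\to C\times X$ and take the images of the other subcurves.

Forgetting $f$ and the stability condition, we get an algebraic stack $\mathfrak{B}_n$ of such curves.
It is smooth over $T$, because the trees are attached to the smooth locus of $C$.
Its deformations may smooth any node of a tree, except those where some $\Gamma_i$ meets the rest of $\Gamma_n$.
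We call a chain over a field \textit{good} if the obstruction map from the tangent space of $\mathfrak{B}_n/T$ to
\[
H^1(\Gamma_n,f^*T_X(-c))
\]
is surjective. Good chains form an open substack $Y_n$ of the stack of chains, and $Y_n$ is smooth over $T$.
Faces of good chains are good: omitting a subcurve other than $\Gamma_n$ allows more deformations,
and the restriction of $H^1$ to $\Gamma_{n-1}$ is surjective. Hence we obtain a simplicial stack $Y_{\bullet}$.

\vspace{2mm}
\noindent
\textbf{STEP 2.}\ We give a criterion for goodness.

Let $\Gamma$ be a comb over an algebraically closed field. A component is a \textit{ghost} if it is contracted in $C\times X$.
A \textit{tooth} at a smooth unmarked point $y$ is a very free curve $g$ with $g(0)=f(y)$, glued to $\Gamma$ at $y$.
Attaching teeth does not change $H^1(\Gamma,f^*T_X(-c))$.
The obstruction to smoothing the node $y$ is the class of the principal part $g'(0)/z$, where $z$ is a local coordinate at $y$
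(cf.\ \cite[Lemma 2.6]{GHS03}).
The classes of a set of teeth span $H^1$ if the following condition holds.
\begin{itemize}
\item[($*$)] For each non-ghost component $D$ of $\Gamma$, no non-zero section of $(f^*\Omega^1_X(c)\otimes\omega_{\Gamma})|_D$
annihilates the vectors $g'(0)$ of all the given teeth on $D$.
\end{itemize}
Indeed, by Serre duality and ($*$), a linear form vanishing on these classes is a global section which vanishes on every non-ghost component.
On a maximal tree of ghosts, it is then a tuple of sections of the dualizing sheaf of that tree, so it is zero.
By (R1), we can satisfy ($*$) with teeth which avoid any given finite set of points.

\vspace{2mm}
\noindent
\textbf{STEP 3.}\ We fix $f\in\cR^{\circ}(C)(W)$ and prove that the fiber of $|Y_{\bullet}(W)|$ over $f$ is weakly contractible.

By the properness of the stack of stable maps \cite{AO01}, the graph of $f$ over $\Frac W$ extends to a stable map $\Gamma_{\min}$ over $W$,
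unique up to unique isomorphism. It is a comb, since it agrees with the graph wherever $f$ is defined.
For any comb $\Gamma$ over $f$, let the \textit{main part} be the closure in $\Gamma$ of the copy of $C_{\Frac W}$.
Its stabilization is $\Gamma_{\min}$.
By (R1) and Hensel's lemma, teeth on the closed fiber extend over $W$.
Goodness is checked on the closed fiber, so the fiber over $f$ is non-empty by STEP 2.

After subdivision, a map from a sphere to this fiber is given by a finite poset $P$, a comb $\Gamma(\sigma)$ for each $\sigma\in P$,
and compatible good chains $\Gamma(\sigma_0)\subset\cdots\subset\Gamma(\sigma_r)$ for all $\sigma_0<\cdots<\sigma_r$.
Here we use the same symbol for a subcurve and for its stabilization.

For each $\tau\in P$, choose a finite set $N_{\tau}$ of teeth over $W$ on the non-ghost components of the closed fiber of $\Gamma(\tau)$.
We require that ($*$) hold on each of these components, viewed in $\Gamma(\sigma)$, for every $\sigma\ge\tau$.
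We choose the attaching points so generally that, in every $\Gamma(\sigma)$ and in $\Gamma_{\min}$, those which occur are distinct smooth points.
We define the following combs.
\begin{itemize}
\item $\Gamma^+(\sigma)$ is $\Gamma(\sigma)$ with the teeth $N_{\tau}$ for all $\tau\le\sigma$.
\item $\Gamma^-(\sigma)$ is the main part with those teeth of $N_{\tau}$, $\tau\le\sigma$, which are attached to it.
\item $\Gamma^{\infty}$ is $\Gamma_{\min}$ with those teeth of $N_{\tau}$, $\tau\in P$, which are attached to the main part.
\end{itemize}
For $\sigma_0<\cdots<\sigma_r$ and $0\le i\le r$, consider the chains
\begin{itemize}
\item[(a)] $\Gamma(\sigma_0)\subset\cdots\subset\Gamma(\sigma_i)\subset\Gamma^+(\sigma_i)\subset\cdots\subset\Gamma^+(\sigma_r)$,
\item[(b)] $\Gamma^-(\sigma_0)\subset\cdots\subset\Gamma^-(\sigma_i)\subset\Gamma^+(\sigma_i)\subset\cdots\subset\Gamma^+(\sigma_r)$,
\item[(c)] $\Gamma^-(\sigma_0)\subset\cdots\subset\Gamma^-(\sigma_r)\subset\Gamma^{\infty}$.
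\end{itemize}
They are the simplices of two prisms and a cone, which together form a null-homotopy. It remains to show that they are good.

For (a), the new teeth do not change $H^1$, and each deformation of the curves in the original good chain extends by carrying the teeth along.
For (b), let $D$ be a non-ghost component of the closed fiber of $\Gamma(\sigma_r)$.
If $D$ lies in the main part, we use the teeth of $N_{\sigma_0}$ on $D$.
Otherwise, we use the teeth of $N_{\sigma_h}$ on $D$, where $h\ge i$ is minimal with $D\subset\Gamma(\sigma_h)$.
In both cases no member of the chain separates these teeth from $D$, so their nodes may be smoothed.
Hence (b) is good by STEP 2. For (c), we use the teeth of $N_{\sigma_0}$ in the same way.
\end{proof}

\subsection{Reduction along a skeleton}

Let $C$ be a prestable curve over $V$ with smooth generic fiber.
An \textit{expansion} of $C$ over $T$ is a contraction $C'\to C_T$ of marked curves which is an isomorphism over $T_{\Omega}$
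and which only inserts chains of rational curves at nodes and markings.
Over a test ring, the expansions form a directed set.
We define $\cA(C)(T)$ as the homotopy colimit of $\cR^{\circ}(C')(\overline{T})$ over the expansions $C'$ over $T$.
On test rings, $\cA(C)$ takes values in sets.

\begin{prop}\label{prop:reduction}
Reduction modulo $\fm$ defines a universal equivalence
\[
\red:\cR^{\circ}(C_{\Omega})^{\an}\to\cA(C),
\]
which is surjective on test rings.
\end{prop}
\begin{proof}
Let $W$ be a test ring and $f\in\cR^{\circ}(C_{\Omega})(W[1/\pi])$.
Take the stable model over $W$ of the graph of $f$, and contract the trees without markings which meet the rest of the curve in a single point.
The result is an expansion $C'$ on which $f$ is defined near the nodes and the markings.
Hence, on test rings, $\cR^{\circ}(C_{\Omega})^{\an}$ is the homotopy colimit of the $\cR^{\circ}(C')$.

Write both homotopy colimits as realizations of simplicial presheaves over the presheaves of strings of expansions.
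Then it is enough to prove the assertions for $\cR^{\circ}(C')\to\overline{\cR^{\circ}(C')}$, where $C'$ is prestable over an affine $V$-scheme.
Apply Proposition \ref{prop:resolution} to both $W$ and $\overline{W}$.
It identifies this map with $|Y_{\bullet}|\to|\overline{Y_{\bullet}}|$ on test rings, and Lemma \ref{lem:nearby} (3) applies in each degree.
\end{proof}

We describe $\cA(C)(W)$ concretely. Set $\kappa=\Frac\overline{W}$.
An element is a morphism $C'_{\kappa}\to X$ sending the markings to $x_0$, up to refinement of the expansion $C'$.
Indeed, after a refinement such a morphism extends over $\overline{W}$ near the nodes and the markings, by stable reduction as above.
We call the components of the curves $C'_{\kappa}$ \textit{vertices}.
A vertex is a valuation $\zeta$ of $\Frac(W)(C)$ over the valuation ring $W_{\fm W}$, with residue field $\kappa(\zeta)$.
An element $f$ is determined by the points $f_{\zeta}\in X(\kappa(\zeta))$, and $\red$ reduces a map at every vertex.
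We need two examples.

\begin{itemize}
\item Let $I=[r_0,r_1]$ with $r_0<r_1$ in $|\Omega^{\times}|$.
Let $C$ be the model of $\PP^1$ whose two components are the Gauss points $|t|=r_0$ and $|t|=r_1$.
The vertices are the Gauss points $|t|=|a|$ between them, which we call \textit{circles}.
For $x,y\in X(k)$, let $L_I(x,y)\subset\cA(C)$ consist of the elements which are constant with value $x$ on the outer circle and $y$ on the inner circle.
We call them \textit{paths}. Paths can be concatenated, and they extend by constants to larger intervals.
We set $L(x,y)=\bigcup_IL_I(x,y)$.

\item Let $E_q=\mathbb{G}_m/q^{\ZZ}$ be the Tate curve with its nodal model, marked at $t=1$.
Its vertices are the circles modulo $q^{\ZZ}$ and the Gauss points $|t-1|=|a|<1$. The latter form the \textit{leg}.
\end{itemize}

Let $\psi\in\Frac(W)(t)$ map each vertex of a segment to a vertex.
On a circle $|t|=|a|$, this holds whenever $\psi(at)/b$ has non-constant reduction for some $b$.
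We then define $\psi^*f$ on this segment by $(\psi^*f)_{\zeta}=f_{\psi(\zeta)}$.
To see that this is again an element of $\cA$, lift the relevant part of $f$ to a rational map $\tilde{f}$ on $\PP^1$ by Proposition \ref{prop:reduction}.
Then $\psi^*f$ is the reduction of $\tilde{f}\circ\psi$.
The lift spreads out from $W$ to a scheme of finite presentation, so $\psi^*$ is a morphism of sheaves, also when $\psi$ depends on a parameter.
On a leg, we use only functions which are regular at the marked point.
We may use different functions on two segments if they have the same reduction at the common vertex.

\subsection{Acyclicity of the space of rational maps}

\begin{lem}\label{lem:interval}
The map $L_I(x,y)\to L(x,y)$ is injective on homology.
\end{lem}
\begin{proof}
Let $I\subset I'$, and choose $a\in\Omega$ with $|a|$ in the interior of $I$.
For large $N$, the function $\psi=a(t/a)^N$ defines $\psi^*:L_{I'}(x,y)\to L_I(x,y)$.
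For $\lambda\in\Aff^1_V$, the polynomial $(1-\lambda)t+\lambda\psi$ maps circles to circles.
Since $\max(|\lambda|,|1-\lambda|)=1$, it preserves the regions $|t|\ge r_1$ and $|t|\le r_0$.
Hence it gives a homotopy on $L_I(x,y)$ from the identity to the restriction of $\psi^*$.
\end{proof}

\begin{lem}\label{lem:connected}
$L_I(x,y)$ is connected.
\end{lem}
\begin{proof}
It is non-empty by (R1). By Lemma \ref{lem:interval}, it is enough to treat $L(x,y)$.
Every non-empty rigid space over $\Omega$ has a rational point.
Hence $H_0(L(x,y))$ has as a basis the set $\Pi(x,y)$ of $V$-points modulo connected families.
Paths can be translated by $t\mapsto at$ with $a$ in a connected annulus, so concatenation makes $\Pi$ a category with object set $X(k)$.

Suppose first that $X=\PP^1$, and choose a coordinate in which $x$ and $y$ are finite.
Two paths lift to $f,f'\in\Omega(t)$ by Proposition \ref{prop:reduction}, and $(1-\lambda)f+\lambda f'$ joins them.
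Thus $\Pi(x,y)$ has one element in this case.

For general $X$, a map $g:\PP^1\to X$ and points $a,b\in\PP^1(k)$ therefore determine a class $[g;a,b]\in\Pi(g(a),g(b))$.
These classes satisfy $[g;a,b][g;b,c]=[g;a,c]$ and $[g;a,a]=1$, and they generate $\Pi$. In particular, $\Pi$ is a groupoid.
For finite $a$ and $b$, the class $[g;a,b]$ is represented by the map $g((at+b)/(t+1))$ on one circle.

By (R1), there is an \'etale cover $\{N_i\to X\}$ by connected schemes, with algebraic families $\gamma_i$ of rational curves from $x_0$ to the points of $N_i$.
The functions $\gamma_i\gamma_j^{-1}:N_i\times_XN_j\to\Pi(x_0,x_0)$ are locally constant and form a cocycle.
Since $X$ is normal and satisfies (R2), this cocycle is trivial.
After multiplying each $\gamma_i$ by a constant loop, we obtain well-defined classes $m(y)\in\Pi(x_0,y)$ for all $y\in X(k)$.
For any $g$ and $a$, the function
\[
s\mapsto m(g(a))\,[g;a,s]\,m(g(s))^{-1}
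\]
is \'etale locally constant on $\PP^1$, and it equals $1$ at $s=a$.
Hence every element of $\Pi(x,y)$ equals $m(x)^{-1}m(y)$.
\end{proof}

Let $0<|q|<1$ and $Q=q^{\ell}$. We consider the two isogenies
\[
\varphi:E_q\to E_Q,\quad t\mapsto t^{\ell},\qquad\qquad \varphi':E_Q\to E_q,\quad t\mapsto t.
\]
They map vertices to vertices. Hence they act on $\cA$ by pull-back, compatibly with $\red$.

\begin{lem}\label{lem:isogeny}
The map $\varphi'^*:\cA(E_q)\to\cA(E_Q)$ is injective on homology.
\end{lem}
\begin{proof}
\textbf{STEP 1.}\ We prove that $\varphi^*:\cA(E_Q)\to\cA(E_q)$ is injective on homology.

Choose a square root $q^{1/2}$. Define $\psi=t$ on the leg of $E_Q$, and
\[
\psi=t\left(\frac{t+q^{1/2}}{t+q^{\ell/2}}\right)^2
\]
on the segment $|Q|\le|t|\le1$.
Away from two circles, the leading term of $\psi$ is $t$, $q/t$ or $qt/Q$, and $\psi$ has non-constant reduction on every circle.
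The leading terms at the two ends are $t$ and $qt/Q$, which are compatible with the periods.
Hence $\psi$ defines $\psi^*:\cA(E_q)\to\cA(E_Q)$, and $\psi^*\varphi^*$ is the pull-back by $\psi^{\ell}$.

For $\lambda\in\Aff^1_V$, set $\theta=(1-\lambda)t+\lambda\psi^{\ell}$.
On a circle, either one summand dominates, or the reduction of $\theta$ has the form $ct+h^{\ell}$ with $c\neq0$ and $h\in\kappa(t)$.
The latter is non-constant, because a polynomial of degree one is not an $\ell$-th power.
Thus $\theta$ maps circles to circles.
At $|t|=1$, both $\theta(t)$ and $\theta(Qt)/Q$ reduce to $(1-\lambda)t+\lambda t^{\ell}$.
On the leg, $\theta-1$ is a polynomial in $t-1$ without constant term whose coefficients generate the unit ideal.
So $\theta$ maps the leg to itself.
Therefore $\theta^*$ is a homotopy from the identity of $\cA(E_Q)$ to $\psi^*\varphi^*$.

\vspace{2mm}
\noindent
\textbf{STEP 2.}\ We transfer the result to $\varphi'$.

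By Proposition \ref{prop:reduction} and Lemma \ref{lem:nearby} (1), STEP 1 says that the map
\[
\varphi^*:\cR^{\circ}(E_{Q,\Omega})\to\cR^{\circ}(E_{q,\Omega})
\]
of presheaves over $\Omega$ is injective on homology. This statement does not involve the valuation of $\Omega$.

The modular curve $Y_0(\ell)$ over $k$ is irreducible \cite{DR73}.
The $j$-invariants of $E_q$ and $E_Q$ are not in $k$, so both $\varphi$ and $\varphi'$ lie over its generic point.
Hence some $k$-automorphism of the field $\Omega$ carries $\varphi$ to an isogeny isomorphic to $\varphi'$.
Since $X$ and $x_0$ are defined over $k$, the map $\varphi'^*$ is also injective on the homology of $\cR^{\circ}$.
We apply Proposition \ref{prop:reduction} and Lemma \ref{lem:nearby} (1) once more.
\end{proof}

\begin{prop}\label{prop:paths}
$L_I(x,y)$ is acyclic.
\end{prop}
\begin{proof}
Suppose first that $x=y$, and take $x_0=x$. Write $L_I=L_I(x,x)$, and assume that it is not acyclic.
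By Lemma \ref{lem:connected}, there is a least $j\ge1$ with $H_j(L_I)\neq0$.
After a translation, we may choose $q$ with $I\subset(|q|,1)$.
Let $\iota:L_I\to\cA(E_q)$ be the extension by constants.

The function $(t+q)/(t+1)$ maps the circles onto the segment which comes down the leg at $1$, runs once around $E_q$, and returns along the leg at $q$.
Pull-back by this function is a map $\cA(E_q)\to L(x,x)$ whose composition with $\iota$ is the inclusion.
By Lemmas \ref{lem:interval} and \ref{lem:isogeny}, the map $\varphi'^*\iota$ is injective on homology.

On the other hand, $\varphi'^*\iota(f)$ consists of $\ell$ copies of $f$, placed on the intervals $|q|^iI$ for $0\le i<\ell$.
Thus $\varphi'^*\iota$ factors as
\[
L_I\xrightarrow{\ \text{diagonal}\ }(L_I)^{\ell}\xrightarrow{\ \mu\ }\cA(E_Q).
\]
The restrictions of $\mu$ to the $\ell$ factors are homotopic, through translations by $a$ with $|q|^{\ell-1}\le|a|\le1$.
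By the minimality of $j$, we have $H_j((L_I)^{\ell})=H_j(L_I)^{\oplus\ell}$.
Hence $\varphi'^*\iota$ acts on $H_j$ as $\ell$ times one map, which is zero. This is a contradiction.

For general $x$ and $y$, choose paths $\gamma$ from $y$ to $x$ and $\gamma'$ from $x$ to $y$.
The map $f\mapsto f\gamma\gamma'$ from $L_I(x,y)$ to $L(x,y)$ factors through some $L_{I'}(x,x)$, which is acyclic.
By Lemma \ref{lem:connected}, this map is homotopic to the inclusion. The assertion follows from Lemma \ref{lem:interval}.
\end{proof}

\begin{thm}\label{thm:acyclic}
For every smooth projective connected curve $C$ over $k$, the presheaf $\cR(C)$ is acyclic.
\end{thm}
\begin{proof}
Let $\mathcal{C}$ be an unmarked prestable curve over $k[[\pi]]$ with smooth generic fiber.
On test rings we have $\cR(\mathcal{C}_V)=\cR(\mathcal{C}_{\Omega})^{\an}$, and $\mathrm{sp}$ factors through $\red$.
An element $f\in\cR(\mathcal{C}_k)(k)$ is a morphism from the normalization of $\mathcal{C}_k$ to $X$.
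The fiber of $\cA(\mathcal{C}_V)$ over $f$ is $\prod_eL_{I_e}(x_e,y_e)$.
Here $e$ runs over the nodes, $I_e$ is given by the annulus at $e$, and $x_e,y_e$ are the values of $f$ on the two branches.
By Propositions \ref{prop:reduction} and \ref{prop:paths}, Lemma \ref{lem:fiberwise} (2) applies.
With Lemma \ref{lem:nearby} (1) and (4), we get
\begin{equation}\label{eq:sp}
H_*(\cR(\mathcal{C}_{\Omega}))\cong H_*(\cR(\mathcal{C}_k))=\bigotimes_iH_*(\cR(C_i)),
\end{equation}
where the $C_i$ are the normalizations of the components of $\mathcal{C}_k$.

Apply \eqref{eq:sp} to $\PP^1$ and to its blow-up at a closed point of the special fiber.
It follows that a projection $\cR(\PP^1)\times\cR(\PP^1)\to\cR(\PP^1)$ is an equivalence. Hence $\cR(\PP^1)$ is acyclic.

Let $C$ have genus $g\ge1$, and let $C^0$ be an irreducible rational curve with $g$ nodes.
Since $k((\pi))$ has infinite transcendence degree over $k$, both $C$ and $C^0$ have deformations over $k[[\pi]]$ whose generic fibers are generic in moduli.
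The moduli space is irreducible \cite{DM69}, so these generic fibers correspond under a $k$-automorphism of $\Omega$.
By \eqref{eq:sp}, we get $H_*(\cR(C))\cong H_*(\cR(\PP^1))$.
\end{proof}

\subsection{Zero-cycles over function fields of curves}

For $Z\to U$, let $c(Z/U)$ be the group of relative zero-cycles which are finite over $U$, with coefficients in $\ZZ[1/p]$ \cite{SV96, SV00}.
For normal connected $U$, it is free on the integral closed subschemes of $Z$ which are finite and surjective over $U$.
Let $c^0(Z/U)$ be the subgroup of cycles of degree zero, and let $\Delta^{\bullet}$ be the algebraic simplices.

\begin{defi}
For a field $F\supset k$, we set
\[
A_k(F)_n=\varinjlim_U c^0(X\times_kU/U),
\]
where $U$ runs over the open subsets of $\Delta^n_F$ which contain $\Delta^n(k)$.
The alternating sum of the face maps makes $A_k(F)$ a complex, functorial in $F$.
\end{defi}

\noindent
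This is a variant of the semi-local Suslin complexes used for birational motives in \cite{KL10}.

\begin{prop}\label{prop:suslin}
If $C$ is a smooth projective connected curve over $k$, then the complex $A_k(k(C))\otimes\Lambda$ is exact.
\end{prop}
\begin{proof}
For a $k$-scheme $T$, set $G_X(T)=\varinjlim c(X\times U/U)$, where $U\subset C_T$ is open and dense in every fiber.
Let $G\subset G_X$ be the part of degree zero.
It is a presheaf with transfers, and $G(\Delta^{\bullet}_k)=A_k(k(C))$.
For a test ring $W$, set $F=\Frac(W)(C)$.
The local ring of $C_W$ at the generic point of the closed fiber is a valuation ring with fraction field $F$.
Hence $G_X(W)$ is the group of zero-cycles on $X_F$ with coefficients in $\ZZ[1/p]$.

\vspace{2mm}
\noindent
\textbf{STEP 1.}\ We prove that $G$ is acyclic as a presheaf of sets.

Let $\mathcal{O}(T)$ be the category of finite locally free morphisms $Z\to U$, with $U$ as above and $Z$ smooth over $T$, up to shrinking $U$.
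Then $\mathcal{O}(W)$ is equivalent to the category of finite reduced $F$-schemes.
Indeed, $Z$ is normal, and hence it is determined by its generic fiber.
Conversely, a finite extension of $F$ gives a map from a smooth curve to $C$, and the stable model of this map provides $Z$.

Let $B_n(X)(T)$ be the groupoid of the following data:
a string $Z_0\to\cdots\to Z_n$ in $\mathcal{O}(T)$, a cycle in $\varinjlim c(Z_0/U)$, and an element of $\cR(Z_n)(T)$.
Push-forward of the cycle defines $|B_{\bullet}(X)|\to G_X$.
The finite reduced $F$-schemes over $X_F$ form a filtered category, and the colimit of their groups of zero-cycles is $G_X(W)$.
Hence this map is an equivalence by Lemma \ref{lem:points}. The same holds with $\Spec k$ in place of $X$.

The base change of $B_n(X)\to B_n(\Spec k)$ to an affine scheme $T$ has the form $\cR(Z_n)\to T$.
It is an equivalence by Theorem \ref{thm:acyclic} and Lemma \ref{lem:fiberwise} (1).
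Therefore the degree map from $G_X$ to the constant sheaf $\ZZ[1/p]$ is an equivalence, and its fiber $G$ is acyclic.

\vspace{2mm}
\noindent
\textbf{STEP 2.}\ We conclude by the method of Suslin and Voevodsky.

The Breen--Deligne resolution \cite[Theorem 4.5]{Sch19} resolves $G$ functorially by finite sums of sheaves $\ZZ[G^a]$.
Each $G^a$ is acyclic by STEP 1. Comparing with the resolution of the zero sheaf, we get $\RHom_h(G,\Lambda)=0$.

\'Etale cohomology with coefficients in $\Lambda$ is homotopy invariant.
Hence we also have $\RHom_h(G(-\times\Delta^{\bullet}),\Lambda)=0$ \cite[Section 7]{SV96}.
The homology presheaves of $G(-\times\Delta^{\bullet})\otimes^{L}\Lambda$ are homotopy invariant, have transfers, and are $\ell$-torsion.
By rigidity \cite[Theorem 4.4]{SV96}, their sections on smooth varieties are \'etale locally constant.
By \cite{dJ96}, their h-sheafifications are therefore the constant sheaves with values $H_j(A_k(k(C))\otimes\Lambda)$.
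It follows that these groups vanish.
\end{proof}

\section{Berkovich spaces of separably rationally connected varieties}\label{section:berk}

Until Theorem \ref{thm:berk}, $K$ is an algebraically closed complete non-archimedean field,
and $X$ is a smooth projective separably rationally connected variety over $K$.

\subsection{Generic curves through a valuation}

Let $F\supset K$ be a field, let $x_1,\ldots,x_n\in F$ be algebraically independent, and let $N\ge1$.
Let $F'=F(t,b_{ij})$ be purely transcendental in $t$ and $b_{ij}$, for $1\le i\le n$ and $1\le j\le N$.
We define $b_{i0}\in F'$ by
\[
x_i=b_{i0}+b_{i1}t+\cdots+b_{iN}t^N,
\]
and we write $K(b)=K(b_{ij}\mid 0\le j\le N)$.
An absolute value on $F$ which is monomial in $x$ has a Gauss extension to $F'$ with $|t|=1$ and $|b_{ij}|=|x_i|$ for $j\ge1$.
This extension is monomial in $(b,t)$, and $|b_{i0}|=|x_i|$.

\begin{lem}\label{lem:bertini}
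Let $k_1$ be an algebraic extension of $K(b)$. Then the following hold.
\begin{enumerate}
\item The reduced ring of $F'\otimes_{K(b)}k_1$ is a field. We denote it by $F'k_1$.
\item Fix an absolute value on $F$ which is monomial in $x$, and an absolute value on $k_1$ which extends the resulting one on $K(b)$.
Then exactly one absolute value on $F'k_1$ extends those on $F'$ and $k_1$.
\end{enumerate}
\end{lem}
\begin{proof}
For a valued field $M$, let $G(M)$ be the absolute Galois group of its henselization,
that is, the group of isometric $M$-automorphisms of an algebraic closure.
For (2), it is enough to show that $G(F')\to G(K(b))$ is surjective.
The same argument with trivial absolute values proves (1).
We use repeatedly that $G(M(z))\to G(M)$ is surjective for a Gauss extension $M(z)$.

First we show that $G(K(b,t))\to G(K(b))\times G(K(x))$ is surjective.
Both projections are surjective. By Goursat's lemma, the image is the fiber product of two surjections
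$\chi:G(K(b))\to H$ and $\chi':G(K(x))\to H$.
Adjoin a second Gauss variable $t'$ with $|t'|=1$, and set $x'_i=\sum_jb_{ij}t'^j$.
Replacing $t$ by $t'$, we get a surjection $\chi'':G(K(x'))\to H$ such that $\chi'=\chi=\chi''$ on $G(K(b,t,t'))$.

Since $|t-t'|=1$, the absolute value on $K(b,t,t')$ is monomial in $x$, $x'$, $t$, $t'$ and the $b_{ij}$ with $j\ge2$.
By Theorem \ref{thm:tensor}, any pair of isometric automorphisms of the algebraic closures of $K(x)$ and $K(x')$
extends to their tensor product over $K$, whose norm is monomial in $(x,x')$.
Hence $G(K(b,t,t'))\to G(K(x))\times G(K(x'))$ is surjective. Together with $\chi'=\chi''$, this forces $H=1$.

Let $M$ be the algebraic closure of $K(x)$, and let $z$ denote $t$ and the $b_{ij}$ with $j\ge1$.
The group $G(M(z))$ is the kernel of $G(K(b,t))\to G(K(x))$. By what we have shown, it surjects onto $G(K(b))$.
We may enlarge $F$ so that it contains $M$.
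Then $G(F(z))\to G(M(z))$ is surjective, by Theorem \ref{thm:tensor} applied over $M$ to $F$ and an algebraic closure of $M(z)$.
Since $F(z)=F'$, this proves the lemma.
\end{proof}

\begin{lem}\label{lem:kill}
Let $F/K$ be finitely generated with transcendence basis $x$, and let $\xi\in H_j(A_K(F)\otimes\Lambda)$.
Then there are $N$ and a finite extension $k_1/K(b)$ such that $\xi$ vanishes in $H_j(A_K(F'k_1)\otimes\Lambda)$.
\end{lem}
\begin{proof}
Let $k$ be an algebraic closure of $K(b)$. Then $F'k$ is finite over $k(t)$, so it is the function field of a curve over $k$.

We claim that any $K$-linearly independent $e_1,\ldots,e_a\in F$ are $k$-linearly independent in $F'k$ for large $N$.
After taking $p$-th powers repeatedly, we may assume that they are regular functions on a variety $S$ which is \'etale over $\Spec K[x]$.
Expand them in power series at a closed point of $S$, lying over $x^0\in K^n$.
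After a linear change of the $e_{\mu}$, there are positive integers $w_i$ such that
the substitution $x_i=x_i^0+t^{w_i}$ gives series with distinct orders $o_1,\ldots,o_a$.
Let $N\ge\max w_i$. The variety $S\times_{\Spec K[x]}\Spec K[b,t]$ is \'etale over $\Spec K[b,t]$.
The function $\det(\partial_t^{[o_{\nu}]}e_{\mu})$ on it is non-zero at the point given by this arc and $t=0$.
Hence it is a non-zero function. The Hasse derivatives in $t$ extend $k$-linearly, so the claim follows.

Let $U\subset\Delta^m_F$ be an open subset containing $\Delta^m(K)$.
Write equations of its complement as $\sum_{\mu}g_{\nu\mu}e_{\mu}$,
where the $g_{\nu\mu}$ are polynomials over $K$ and the $e_{\mu}\in F$ are $K$-linearly independent.
The $g_{\nu\mu}$ have no common zero on $\Delta^m(K)$, and hence none on $\Delta^m(k)$.
By the claim, the base change of $U$ to $F'k$ contains $\Delta^m(k)$ for large $N$.

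Represent $\xi$ by a chain $z$ with $\partial z=\ell z'$, and apply this to the domains of $z$ and $z'$.
For large $N$, the image of $\xi$ over $F'k$ comes from the homology of $A_k(F'k)\otimes\Lambda$, which is zero by Proposition \ref{prop:suslin}.
Since $A_K$ commutes with filtered unions of fields, a finite extension $k_1$ suffices.
\end{proof}

\subsection{Gluing along a skeleton}

We fix $\Sigma$ as in Lemma \ref{lem:skeleton}.

\begin{defi}
A \textit{field over $\Sigma$} assigns to each non-empty closed subset $P\subset\Sigma$ a field $\fF(P)\supset K(X)$
and a continuous lift $P\to|\fF(P)|$ of the inclusion $P\subset|K(X)|$.
It also includes compatible $K(X)$-embeddings $\fF(P)\to\fF(P')$ for $P'\subset P$, which respect these lifts.

We call $\fF$ \textit{monomial} if every finite subset of each $\fF(P)$ lies in a finitely generated subfield $F$ with the following property:
on each member of some finite closed cover of $P$, the absolute values are monomial in one transcendence basis of $F$.
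\end{defi}

\begin{lem}\label{lem:field}
There is a field $\fF$ over $\Sigma$ such that, for every $P$ and $j$, every class in $H_j(A_K(\fF(P))\otimes\Lambda)$
vanishes on the members of some finite closed cover of $P$.
\end{lem}
\begin{proof}
The constant field $K(X)$ over $\Sigma$ is monomial by Lemma \ref{lem:skeleton} (2), and filtered unions of monomial fields are monomial.
By transfinite iteration, it is enough to enlarge a monomial $\fF$ to another monomial field over $\Sigma$
so that one given class $\xi$ on $P$ vanishes on a finite closed cover.

Passing to a finite closed cover of $P$, we may assume that $\xi$ comes from a finitely generated $F\subset\fF(P)$
and that the absolute values on $P$ are monomial in a transcendence basis $x$ of $F$.
Take $N$ and $k_1$ as in Lemma \ref{lem:kill}. We get a continuous map from $P$ to the absolute values on $K(b)$ which are monomial in $b$.
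By Theorem \ref{thm:ducros}, after passing to another finite closed cover, we may assume that it lifts continuously to $|k_1|$.
We treat the members of the cover one after another, with new variables each time.

For closed $P'\subset P$, we replace $\fF(P')$ by the field $\fF(P')'k_1$ of Lemma \ref{lem:bertini} (1). We keep the other values.
By Lemma \ref{lem:bertini} (2), each point of $P'$ determines a unique absolute value on the new field.
By uniqueness, these are compatible with the embeddings.
The resulting lift of $P'$ has a closed graph. Its image is relatively compact, because $\fF(P')'k_1$ is finite over $\fF(P')'$.
Hence it is continuous.
The new field over $\Sigma$ is monomial, since we have only adjoined Gauss variables and algebraic elements.
The class $\xi$ vanishes on $P$ by the choice of $k_1$.
\end{proof}

\begin{prop}\label{prop:ell}
We have $H^m(X^{\an},\Lambda)=0$ for all $m>0$.
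The same holds for $\mathbb{F}_p$-coefficients if the torsion order of $X$ is prime to $p$.
\end{prop}
\begin{proof}
Let $B$ be the realization of a simplicial $\Lambda$-vector space of type $K(\Lambda,m)$.
We represent a class $\alpha\in H^m(X^{\an},\Lambda)$ by a continuous map $a:X^{\an}\to B$.
By Lemma \ref{lem:skeleton} (1), it is enough to show that $a|_{\Sigma}$ is homotopic to a constant.

\vspace{2mm}
\noindent
\textbf{STEP 1.}\ We send algebraic chains to topological chains.

Let $F\supset K$ be a field, and let $P\to|F|$ be a continuous map from a compact Hausdorff space.
We identify the topological simplex with
\[
\Delta^n_{\mathrm{top}}=\{\rho\in[0,1]^{n+1}\mid\max_i\rho_i=1\}
\]
by radial projection. Let $s_0,\ldots,s_n$ be the coordinates of $\Delta^n_F$.
Given $v\in|F|$ and $\rho\in\Delta^n_{\mathrm{top}}$, choose $i$ with $\rho_i=1$,
and take the Gauss seminorm over $v$ with $|s_j|=\rho_j$ for $j\neq i$.
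It does not depend on $i$, it is continuous in $(v,\rho)$, and it is compatible with faces.
It lies over the generic point of a face, and hence over every open set $U\supset\Delta^n(K)$.

An effective integral cycle of degree $d$ in $c(X\times U/U)$ gives a morphism $U\to\mathrm{Sym}^dX$, compatibly with sums and with base change
\cite[Section 6]{SV96}. We obtain a continuous map
\[
P\times\Delta^n_{\mathrm{top}}\to(\mathrm{Sym}^dX)^{\an}=(X^d)^{\an}/\mathfrak{S}_d\to(X^{\an})^d/\mathfrak{S}_d\to B,
\]
where the last arrow adds the values of $a$.
Since $p$ is invertible on $B$, this extends to a natural map of complexes
\[
r:A_K(F)\otimes\Lambda\to M(P),\qquad M(P)_n=\Map(P\times\Delta^n_{\mathrm{top}},B).
\]
The homology groups of $M(P)$ are the homotopy groups of $\Map(P,B)$.
For $F=K(X)$ and $P=\Sigma$, we have $r([\eta]-[x_0])=a|_{\Sigma}-a(x_0)$.

\vspace{2mm}
\noindent
\textbf{STEP 2.}\ We prove that $\alpha=0$.

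Consider the site of closed subsets of $\Sigma$ with finite covers.
The presheaf of spaces $P\mapsto\Map(P,B)$ is $m$-truncated, and it satisfies descent.
Indeed, maps glue along two closed subsets, and the restriction maps are Kan fibrations by Borsuk's homotopy extension theorem.

Take $\fF$ as in Lemma \ref{lem:field}.
By STEP 1 and the Dold--Kan correspondence, the presheaf $P\mapsto A_K(\fF(P))\otimes\Lambda$ maps to this truncated sheaf.
All homotopy sheaves of the source vanish by Lemma \ref{lem:field}, so the map factors through the final sheaf.
Hence $r([\eta]-[x_0])$ is homotopic to $r(0)=0$ on $\Sigma$, and $\alpha=0$.

\vspace{2mm}
\noindent
\textbf{STEP 3.}\ We treat $\mathbb{F}_p$-coefficients.

Let $N$ be the torsion order. Since $X$ is proper, rational equivalence of zero-cycles is generated by finite correspondences from $\Delta^1$
\cite[Exercise 2.21]{MVW06}.
Thus $N([\eta]-[x_0])$ is the boundary of a cycle with integer coefficients which is finite over $\Delta^1_{K(X)}$.
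For such cycles, STEP 1 also applies to $B=K(\mathbb{F}_p,m)$.
It shows that $N\alpha|_{\Sigma}=0$ for every $\alpha\in H^m(X^{\an},\mathbb{F}_p)$. If $p\nmid N$, then $\alpha=0$.
\end{proof}

\subsection{Contractibility after inverting $p$}

\begin{lem}\label{lem:pi1}
$X^{\an}$ is simply connected.
\end{lem}
\begin{proof}
Let $\widetilde{X}\to X^{\an}$ be the universal cover. It is a connected normal analytic space.
By (R1), there are a dense open subset $U\subset X$, a finite \'etale cover $U'\to U$ of some degree $d$,
and a morphism $U'\times\PP^1\to X$ which is constant at $\infty$ and equals $U'\to U$ at $0$.
The Gauss points of $\PP^1$ give a null-homotopy of $U'^{\an}\to X^{\an}$.
Hence $U'^{\an}\times_{X^{\an}}\widetilde{X}$ has at least $\#\pi_1(X^{\an})$ connected components.

On the other hand, the preimage of $U^{\an}$ in $\widetilde{X}$ is connected \cite[Section 3.3]{Ber90}, so there are at most $d$ components.
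Thus $\widetilde{X}\to X^{\an}$ is finite \'etale. It is algebraic by GAGA, and it is trivial by (R2).
\end{proof}

\begin{thm}\label{thm:berk}
Let $K$ be a complete non-archimedean field of characteristic $p>0$,
and let $X$ be a smooth projective separably rationally connected variety over $K$.
Then $X^{\an}$ is simply connected, and $H_i(X^{\an},\ZZ[1/p])=0$ for all $i>0$.
If the torsion order of $X$ is prime to $p$, then $X^{\an}$ is contractible.
\end{thm}
\begin{proof}
Over the completed algebraic closure of $K$, take a Galois equivariant retraction onto a finite polyhedron $\Upsilon$.
Then $X^{\an}$ is homotopy equivalent to $\Upsilon/H$ for a finite group $H$, which we may assume to act simplicially.
By Proposition \ref{prop:ell} and Lemma \ref{lem:pi1}, $\Upsilon$ is simply connected and $\mathbb{F}_{\ell}$-acyclic for every prime $\ell\neq p$.
It is also $\mathbb{F}_p$-acyclic if the torsion order is prime to $p$.

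By Smith theory for a Sylow subgroup and the transfer, acyclicity modulo any given prime passes from $\Upsilon$ to $\Upsilon/H$ \cite[Chapter III]{Bre72}.
Since $\Upsilon$ is $\mathbb{Q}$-acyclic, every element of $H$ has a fixed point by the Lefschetz theorem.
Hence $\Upsilon/H$ is simply connected \cite{Arm65}.
Its homology is finitely generated, so the assertions follow from the universal coefficient theorem and the theorems of Hurewicz and Whitehead.
\end{proof}

\begin{thm}\label{thm:dual}
Let $\mathcal{X}\to B$ be a projective morphism from a smooth variety onto a smooth curve
over an algebraically closed field of characteristic $p>0$.
Assume that the generic fiber is smooth and separably rationally connected,
and that the support $E$ of a closed fiber has simple normal crossings.
Then the dual complex $\mathcal{D}(E)$ is simply connected and $\ZZ[1/p]$-acyclic.
\end{thm}
\begin{proof}
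Let $K$ be the completion of the function field of $B$ at the image of $E$.
By Thuillier's toroidal retraction (\cite[Th\'eor\`eme 3.26]{Thu07}, see also \cite[Section 3.1]{NX16}),
$\mathcal{D}(E)$ is a deformation retract of $(\mathcal{X}_K)^{\an}$. Hence Theorem \ref{thm:berk} applies.
\end{proof}

\begin{rmk}\label{rmk:p}
The assumption $\ell\neq p$ is essential to the method.
Lemma \ref{lem:nearby} (3) fails for $\mathbb{F}_p$-coefficients, because open discs in characteristic $p$ have Artin--Schreier covers.
The homotopy invariance used in Proposition \ref{prop:suslin} fails for the same reason.
We do not know whether $X^{\an}$ can have $p$-torsion in its homology.
\end{rmk}

\begin{thebibliography}{GHMS05}

\bibitem[AO01]{AO01} D.~Abramovich and F.~Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. \textbf{276} (2001), 89--100.

\bibitem[Arm65]{Arm65} M.~A.~Armstrong, \emph{On the fundamental group of an orbit space}, Proc. Cambridge Philos. Soc. \textbf{61} (1965), 639--646.

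\bibitem[Bar14]{Bar14} J.~Barlev, \emph{$D$-modules on spaces of rational maps}, Compos. Math. \textbf{150} (2014), 835--876.

\bibitem[BY15]{BY15} I.~Ben Yaacov, \emph{Tensor products of valued fields}, Bull. Lond. Math. Soc. \textbf{47} (2015), 42--46.

\bibitem[Ber90]{Ber90} V.~G.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. \textbf{33}, Amer. Math. Soc., 1990.

\bibitem[Ber96]{Ber96} V.~G.~Berkovich, \emph{Vanishing cycles for formal schemes II}, Invent. Math. \textbf{125} (1996), 367--390.

\bibitem[BM21]{BM21} B.~Bhatt and A.~Mathew, \emph{The arc-topology}, Duke Math. J. \textbf{170} (2021), 1899--1988.

\bibitem[BS83]{BS83} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem[Bre72]{Bre72} G.~E.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

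\bibitem[BF19]{BF19} M.~Brown and T.~Foster, \emph{Rational connectivity and analytic contractibility}, J. Reine Angew. Math. \textbf{747} (2019), 45--62.

\bibitem[Bur26]{Bur26} A.~Burke, \emph{The dual complex and RC-invariant functors}, arXiv:2610.30608.

\bibitem[Deb03]{Deb03} O.~Debarre, \emph{Vari\'et\'es rationnellement connexes}, S\'eminaire Bourbaki 905, Ast\'erisque \textbf{290} (2003), 243--266.

\bibitem[dFKX17]{dFKX17} T.~de Fernex, J.~Koll\'ar and C.~Xu, \emph{The dual complex of singularities}, Adv. Stud. Pure Math. \textbf{74} (2017), 103--129.

\bibitem[dJ96]{dJ96} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[DM69]{DM69} P.~Deligne and D.~Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969), 75--109.

\bibitem[DR73]{DR73} P.~Deligne and M.~Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. \textbf{349} (1973), 143--316.

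\bibitem[Duc12]{Duc12} A.~Ducros, \emph{Espaces de Berkovich, polytopes, squelettes et mod\`eles}, Confluentes Math. \textbf{4} (2012), no.~4.

\bibitem[GK15]{GK15} O.~Gabber and S.~Kelly, \emph{Points in algebraic geometry}, J. Pure Appl. Algebra \textbf{219} (2015), 4667--4680.

\bibitem[Gai13]{Gai13} D.~Gaitsgory, \emph{Contractibility of the space of rational maps}, Invent. Math. \textbf{191} (2013), 91--196.

\bibitem[GHMS05]{GHMS05} T.~Graber, J.~Harris, B.~Mazur and J.~Starr, \emph{Rational connectivity and sections of families over curves}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{38} (2005), 671--692.

\bibitem[GHS03]{GHS03} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[HS23]{HS23} D.~Hansen and P.~Scholze, \emph{Relative perversity}, Commun. Amer. Math. Soc. \textbf{3} (2023), 631--668.

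\bibitem[HL16]{HL16} E.~Hrushovski and F.~Loeser, \emph{Non-archimedean tame topology and stably dominated types}, Ann. of Math. Stud. \textbf{192}, Princeton Univ. Press, 2016.

\bibitem[HW26]{HW26} W.~Hu and P.~Wu, \emph{One-cycles on rationally connected varieties}, arXiv:2612.01264.

\bibitem[Hub96]{Hub96} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[Hub98]{Hub98} R.~Huber, \emph{A finiteness result for direct image sheaves on the \'etale site of rigid analytic varieties}, J. Algebraic Geom. \textbf{7} (1998), 359--403.

\bibitem[KL10]{KL10} B.~Kahn and M.~Levine, \emph{Motives of Azumaya algebras}, J. Inst. Math. Jussieu \textbf{9} (2010), 481--599.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[MVW06]{MVW06} C.~Mazza, V.~Voevodsky and C.~Weibel, \emph{Lecture notes on motivic cohomology}, Clay Math. Monogr. \textbf{2}, Amer. Math. Soc., 2006.

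\bibitem[NX16]{NX16} J.~Nicaise and C.~Xu, \emph{The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. \textbf{138} (2016), 1645--1667.

\bibitem[Poi13]{Poi13} J.~Poineau, \emph{Les espaces de Berkovich sont ang\'eliques}, Bull. Soc. Math. France \textbf{141} (2013), 267--297.

\bibitem[Sch19]{Sch19} P.~Scholze, \emph{Lectures on condensed mathematics}, Bonn, 2019.

\bibitem[Sta13]{Sta13} J.~Starr, \emph{Degenerations of rationally connected varieties and PAC fields}, Clay Math. Proc. \textbf{18} (2013), 577--589.

\bibitem[SV96]{SV96} A.~Suslin and V.~Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. \textbf{123} (1996), 61--94.

\bibitem[SV00]{SV00} A.~Suslin and V.~Voevodsky, \emph{Relative cycles and Chow sheaves}, Ann. of Math. Stud. \textbf{143} (2000), 10--86.

\bibitem[Thu07]{Thu07} A.~Thuillier, \emph{G\'eom\'etrie toro\"idale et g\'eom\'etrie analytique non archim\'edienne}, Manuscripta Math. \textbf{123} (2007), 381--451.

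\bibitem[TX26]{TX26} Z.~Tian and Z.~Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\end{thebibliography}

\end{document}
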